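\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}_\mu}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}

\title{\bf Weyl's law in arbitrary\\ sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

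\begin{abstract}
We determine the asymptotics of the eigenvalues of the sub-Laplacian on every closed smooth sub-Riemannian manifold, with no assumption on the singular set. The leading term is obtained by integrating spectral densities of nilpotent homogeneous spaces, which depend both on the point and on the scale. The relative error is a negative power of the eigenvalue. The result follows from a pointwise estimate for the spectral function, uniform on the whole manifold. It turns the two-sided bound of Fefferman and Phong for the counting function into an asymptotic equality outside a set of finite logarithmic measure. In step two no exceptional set is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold with a smooth measure $\mu$, and let $X_1,\dots,X_m$ be smooth vector fields whose brackets of length at most $s$ span every tangent space. By H\"ormander's theorem \cite{Hor67}, the sub-Laplacian $\Delta=\sum_iX_i^*X_i$ has discrete spectrum $\lambda_1\le\lambda_2\le\cdots$. We study the asymptotic behaviour of $\lambda_k$ and of the counting function $N(\lambda)=\#\{k\mid\lambda_k\le\lambda\}$.

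The order of magnitude is known in full generality. Fefferman and Phong \cite{FP} proved that
\begin{equation}\label{eq:FP}
N(\lambda)\asymp\int_M\frac{d\mu(x)}{\mu(B(x,\lambda^{-1/2}))},
\end{equation}
where $B(x,r)$ is the Carnot--Carath\'eodory ball. Asymptotic equalities have been obtained under further hypotheses. M\'etivier \cite{Met} treated equiregular structures. His formula extends to the case where the points of maximal homogeneous dimension have positive measure \cite{CC,Urs}. Menikoff and Sj\"ostrand \cite{MS} studied a class of operators with double characteristics, for which logarithmic factors may appear. The most general results known to us are due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT1,CHT2}. They obtain laws of the form $N(\lambda)\sim C\lambda^\alpha(\log\lambda)^j$ when the singular set is suitably stratified and the structure is nilpotentizable along the strata or is real analytic.

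Two difficulties arise for a general smooth structure. First, the eigenfunctions may concentrate near a singular set with no regularity at all, and there the convergence to the tangent cone is not uniform. Second, $N$ need not be regularly varying (see Example~\ref{ex:plateau}). It is then not equivalent to any expression $C\lambda^\alpha(\log\lambda)^j$, and Karamata's theorem does not recover it from the heat trace.

Our aim is to prove a Weyl law with no hypothesis besides H\"ormander's condition. We replace the tangent cone at $x$ by a model which also depends on the scale $r=\lambda^{-1/2}$. Let $\G$ be the free nilpotent group of rank $m$ and step $s$, with Lie algebra $\fg$. Evaluating the brackets of $rX_1,\dots,rX_m$ at $x$ gives a linear surjection $\fg\to T_xM$. We denote its Jacobian by $\Lambda(x,r)$. Its kernel is almost a subalgebra, and we let $\fh(x,r)$ be a nearest one. For a subalgebra $\fh$, let $\rho(\fh)$ be the spectral function at energy $1$ of the sub-Laplacian of $\exp(\fh)\backslash\G$, evaluated at the base point. The function $\rho$ depends only on $m$ and $s$. We set
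\[
W(\lambda)=\int_M\frac{\rho(\fh(x,\lambda^{-1/2}))}{\Lambda(x,\lambda^{-1/2})}\,d\mu(x).
\]
We show that there is $\gamma=\gamma(m,s)>0$ such that, for all large $\lambda$,
\begin{equation}\label{eq:intro}
N(\lambda-\lambda^{1-\gamma})<W(\lambda)<N(\lambda+\lambda^{1-\gamma}).
\end{equation}
Consequently, if $\nu_k=\inf\{\lambda\ge1\mid W(\lambda)\ge k\}$, then
\[
\lambda_k=\nu_k\bigl(1+O(\nu_k^{-\gamma})\bigr)\qquad\text{as }k\to\infty .
\]
In fact \eqref{eq:intro} holds before integration, at every point of $M$. Theorem~\ref{thm:main} contains the complete statement.

For the counting function, \eqref{eq:intro} gives $N(\lambda)=W(\lambda)(1+O(\lambda^{-\gamma/2}))$ outside a set of finite logarithmic measure. The equivalence $N\sim W$ holds without exceptions when $W$ is regularly varying, and for every structure of step two. For $s\ge3$ we do not know whether the exceptional set can always be removed. It could be if the model operators had no $L^2$ eigenfunctions (Proposition~\ref{prop:noatom}). The asymptotics of $\lambda_k$ is not affected by this question.

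The geometric ingredients of the proof have a long history. The lifting to $\G$ is due to Rothschild and Stein \cite{RS}, and we use it through the exponential map, as in Goodman \cite{Goo}. The function $\Lambda$ is a version of the volume polynomial of Nagel, Stein and Wainger \cite{NSW}. Limits of the kernels above, with moving base point, underlie the characteristic set of Helffer and Nourrigat \cite{HN} and the calculus of Androulidakis, Mohsen and Yuncken \cite{AMY}. Mohsen \cite{Moh} identified the corresponding homogeneous spaces as tangent cones, extending the description of Bella\"{\i}che \cite{Bel}. We need quantitative forms of these facts, and we prove them below.

The spectral argument has two parts. Using finite propagation speed, in the spirit of \cite{CGT,Hor68}, we compare the rescaled wave equation with the one on $\G$ for times as long as a small power of $1/r$. This matches the two spectral measures at a fine resolution. We then show, by an argument of Shnol type, that all the model measures give polynomially large mass to short intervals. The error of the comparison can thus be absorbed by a small shift of the energy, and no regularity of $N$ is required.

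Here is a plan of the paper. Section~\ref{sec:prel} deals with the nilpotent models, and the lower bound for their spectral measures is proved in Section~\ref{sec:models}. Section~\ref{sec:SR} defines $W$ and gives examples. After recalling volume and heat kernel bounds in Section~\ref{sec:heat}, we build the approximation at a given scale in Sections~\ref{sec:approx} and~\ref{sec:push}. Section~\ref{sec:weyl} contains the statement and the proof of the Weyl law. The step two case is treated in Section~\ref{sec:two}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}

The integers $m,s\ge1$ are fixed. The letters $C,c,r_0$ denote positive constants which may depend on the manifold, the measure and the vector fields. They never depend on points, scales, subalgebras or test functions. The letter $L$ denotes an exponent which depends only on $m$ and $s$ and may increase from line to line. A subscript indicates a further dependence. We write $u\asymp v$ if $cv\le u\le Cv$. The Dirac mass at $x$ is $\delta_x$.

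We put $\hat f(t)=\int f(\tau)e^{-it\tau}d\tau$. A function $f$ on $\R$ is of \emph{type $T$} if it is real, even and Schwartz, and $\hat f$ is supported in $[-T,T]$. For such $f$ and any self-adjoint operator $A$,
\begin{equation}\label{eq:cos}
f(A)=\frac1{2\pi}\int_{-T}^T\hat f(t)\cos(tA)\,dt .
\end{equation}
We fix a function $\psi\ge0$ of type $1$ which is positive on $[-1,1]$ and has integral $1$.

\subsection{Free nilpotent groups}

Let $\fg=V_1\oplus\dots\oplus V_s$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$. We complete the generators to a basis $(e_j)$ made of iterated brackets, and we declare this basis orthonormal. We write $w_j$ for the length of $e_j$, and we set
\[
Q=\sum_jw_j,\qquad a=Q+1 .
\]
The dilations are defined by $D_re_j=r^{w_j}e_j$.

The group $\G$ is $\fg$ with the Campbell--Hausdorff product and the Lebesgue measure. The left invariant vector field generated by $e_i$ is
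\[
Y_i(v)=B_0(v)^{-1}e_i,\qquad\text{where}\quad B_0(v)=\int_0^1e^{-t\ad v}\,dt .
\]
Both $B_0$ and $B_0^{-1}$ are polynomial in $v$. Let $U_T$ be the closed Carnot--Carath\'eodory ball of radius $T$ about $0$, relative to $Y_1,\dots,Y_m$. It has measure $cT^Q$, and $|v|\le C\max(T,T^s)$ on $U_T$.

Let $\cL=-\sum_{i=1}^mY_i^2$. We use two standard facts. The first is finite propagation speed \cite{Mel,Sik}: if $u$ is supported in $U_R$, then $\cos(t\sqrt\cL)u$ is supported in $U_{R+|t|}$. The second is the estimate
\begin{equation}\label{eq:sob}
\|u\|_{C^j(U_T)}\le C_jT^{L_j}\|(1+\cL)^{L_j}u\|_{L^2(\G)},\qquad T\ge1 .
\end{equation}
It follows from H\"ormander's estimates \cite{Hor67} near $0$ by left translation, because coordinate derivatives are polynomial combinations of left invariant ones.

For $f$ of type $T\ge1$ we set $k_f=f(\sqrt\cL)\delta_0$, so that $f(\sqrt\cL)u=u*k_f$. By \eqref{eq:cos}, $k_f$ is supported in $U_T$. By \eqref{eq:sob} and duality, $(1+\cL)^{-L}\delta_0\in L^2$. Hence we can fix an integer $p\ge4a$, depending only on $m$ and $s$, such that
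\begin{equation}\label{eq:kf}
\|k_f\|_{C^{8a}}\le CT^L[f],\qquad\text{where}\quad [f]=\sup_\tau\,(1+\tau^2)^p|f(\tau)| .
\end{equation}
For the same reason $k_f$ is smooth.

\subsection{Spectral measures of nilpotent homogeneous spaces}\label{sec:models}

Fix $n$ with $1\le n\le\dim\fg$. We identify a subspace of $\fg$ with the orthogonal projection onto it, and we measure distances between subspaces in the Hilbert--Schmidt norm. Let $\cS$ be the set of subalgebras of codimension $n$. It is a nonempty compact algebraic set. Its elements need not be invariant under dilations.

Each $\fh\in\cS$ is also a subgroup $H$ of $\G$, and the Lebesgue measure of $\fh$ is a Haar measure on $H$. For $u\in C_c^\infty(\G)$ we put $\Pi u(Hg)=\int_Hu(hg)\,dh$. We give $H\backslash\G$ the invariant measure for which $\int\Pi u=\int u$. The fields $Y_i$ descend to $H\backslash\G$ and define there an essentially self-adjoint hypoelliptic operator $\cL_\fh$. We write $o$ for the coset $H$.

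\begin{definition}[Model spectral density]
We denote by $\sigma_\fh$ the spectral measure of $\sqrt{\cL_\fh}$ at $o$, that is, the measure on $[0,\infty)$ such that
$\int f\,d\sigma_\fh=\bigl(f(\sqrt{\cL_\fh})\delta_o\bigr)(o)$. We set
\[
\rho(\fh)=\sigma_\fh([0,1]).
\]
\end{definition}

The map $\Pi$ sends solutions of the wave equation with compactly supported data to solutions of the wave equation. So \eqref{eq:cos} gives, for $f$ of type $T$,
\begin{equation}\label{eq:period}
f(\sqrt{\cL_\fh})\delta_o=\Pi k_f,\qquad
\int f\,d\sigma_\fh=\int_\fh k_f,\qquad
\int f^2\,d\sigma_\fh=\|\Pi k_f\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lem:model}
There is $\eta_0>0$ such that, for all $\fh\in\cS$, $\kappa\in[1/2,2]$ and $0<\eta\le\eta_0$,
\begin{gather}
\int(1+\tau^2)^{-2a}\,d\sigma_\fh(\tau)\le C,\label{eq:temp}\\
\sigma_\fh([\kappa-\eta,\kappa+\eta])\ge c\,\eta^{2Q}.\label{eq:nogap}
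\end{gather}
In particular $\rho\asymp1$ on $\cS$.
\end{lemma}

\begin{proof}
For $R\ge1$ the kernel associated with $\psi(\cdot/R)$ is $R^Qk_\psi\circ D_R$. It is supported in $U_1$ and bounded by $CR^Q$. Thus \eqref{eq:period} gives $\sigma_\fh([0,R])\le CR^Q$, and \eqref{eq:temp} follows.

Since $\fg$ is nilpotent and $\fh\ne\fg$, we have $\fh+[\fg,\fg]\ne\fg$. Choose a linear form $\xi$ vanishing on $\fh+[\fg,\fg]$, with $\sum_{i\le m}\xi(e_i)^2=1$. Then $e^{i\kappa\xi}$ is a character of $\G$ which is trivial on $H$, and $\cL e^{i\kappa\xi}=\kappa^2e^{i\kappa\xi}$. The pairing of $e^{i\kappa\xi}$ with the compactly supported distribution $\cos(t\sqrt\cL)\delta_0$ solves $y''=-\kappa^2y$, with $y(0)=1$ and $y'(0)=0$. Therefore, for $f$ of type $T\ge1$,
\[
f(\kappa)=\int_\G k_f\,e^{i\kappa\xi}=\int_{H\backslash\G}(\Pi k_f)\,e^{i\kappa\xi}.
\]
The function $\Pi k_f$ is supported in the image of $U_T$. On this image the function $\Pi{\bf 1}_{U_{T+1}}$ is at least the measure of $\fh\cap U_1$ in $\fh$, which is at least $c$. So the image has measure at most $CT^Q$. The Cauchy--Schwarz inequality and \eqref{eq:period} give
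\begin{equation}\label{eq:CS}
f(\kappa)^2\le CT^Q\int f^2\,d\sigma_\fh .
\end{equation}
Take $T=\eta^{-2}$ and $f(\tau)=\psi(T(\tau-\kappa))+\psi(T(\tau+\kappa))$. Then $f(\kappa)\ge\psi(0)$ and $0\le f\le C$. Moreover,
\begin{equation}\label{eq:far}
\tau\ge0,\quad|\tau-\kappa|\ge\eta\qquad\Longrightarrow\qquad T|\tau-\kappa|\ge c\,\eta^{-1}(1+\tau).
\end{equation}
For these $\tau$ we have $f(\tau)^2\le C\eta^{4a}(1+\tau^2)^{-2a}$. From \eqref{eq:temp} and \eqref{eq:CS} we obtain
\[
c\,\eta^{2Q}\le\sigma_\fh([\kappa-\eta,\kappa+\eta])+C\eta^{4a}.
\]
As $4a>2Q$, this proves \eqref{eq:nogap}.
\end{proof}

\section{Sub-Riemannian manifolds and their nilpotent models}\label{sec:SR}

Let $M$ be a closed connected smooth manifold of dimension $n\ge1$, with a smooth positive density $\mu$. Let $X_1,\dots,X_m$ be smooth vector fields whose brackets of length at most $s$ span $T_xM$ for every $x$. Every sub-Riemannian structure on $M$, including those of varying rank, is defined by such a family \cite{ABB}. We denote by $d$ the Carnot--Carath\'eodory distance and by $B(x,r)$ its balls. The sub-Laplacian is
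\[
\Delta=\sum_{i=1}^mX_i^*X_i=-\sum_{i=1}^m\bigl(X_i^2+(\dv X_i)X_i\bigr).
\]
Let $(\varphi_k)$ be an orthonormal basis of real eigenfunctions, with eigenvalues $\lambda_k$. The \emph{spectral function} is
\[
e(x,\lambda)=\sum_{\lambda_k\le\lambda}\varphi_k(x)^2,\qquad\text{so that}\quad N(\lambda)=\int_Me(x,\lambda)\,d\mu(x).
\]

Since $\fg$ is free up to step $s$, there is a unique linear map $\beta$ from $\fg$ to vector fields on $M$ such that $\beta e_i=X_i$ for $i\le m$, and $\beta[v,w]=[\beta v,\beta w]$ whenever $v\in V_i$, $w\in V_j$ and $i+j\le s$. We put $\beta^r=\beta\circ D_r$, and we denote by $\beta^r_x:\fg\to T_xM$ its evaluation at $x$. This map is onto. Its kernel and its Jacobian are
\begin{equation}\label{eq:Lambda}
\fk(x,r)=\ker\beta_x^r,\qquad
\Lambda(x,r)=\Bigl(\sum_{j_1<\dots<j_n}\mu_x(\beta^r_xe_{j_1},\dots,\beta^r_xe_{j_n})^2\Bigr)^{1/2}.
\end{equation}
By the Cauchy--Binet formula, $\Lambda(x,r)$ is the factor by which $\beta^r_x:\fk(x,r)^\perp\to T_xM$ multiplies volumes.

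\begin{definition}[Weyl density]\label{def:W}
Fix a Borel map which assigns to each subspace of $\fg$ of codimension $n$ a nearest element of $\cS$. Let $\fh(x,r)$ be the image of $\fk(x,r)$. For $\lambda\ge1$ we set
\[
w(x,\lambda)=\frac{\rho(\fh(x,\lambda^{-1/2}))}{\Lambda(x,\lambda^{-1/2})},\qquad
W(\lambda)=\int_Mw(x,\lambda)\,d\mu(x).
\]
\end{definition}

The density $w(\cdot,\lambda)\mu$ does not depend on $\mu$. Its value at $x$ is determined by $\lambda$ and by the values at $x$ of the brackets of length at most $s$.

\subsection{Examples}

\begin{example}[\emph{Riemannian manifolds}]
If $s=1$, every subspace of $\fg$ is a subalgebra and every model is the Euclidean space $\R^n$. Hence $\rho=(2\pi)^{-n}\omega_n$, where $\omega_n$ is the volume of the unit ball, and $W(\lambda)=(2\pi)^{-n}\omega_n\operatorname{vol}(M)\lambda^{n/2}$.
\end{example}

\begin{example}[\emph{Grushin singularity}]
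Suppose that $m=s=2$ and that, in a chart, $X_1=\partial_1$, $X_2=x_1\partial_2$ and $\mu=dx$. With $e_3=[e_1,e_2]$ we find
\[
\fh(x,r)=\fk(x,r)=\R\,(re_2-x_1e_3),\qquad\Lambda(x,r)=r^2(x_1^2+r^2)^{1/2}.
\]
The tangent cones correspond to the lines $\R e_2$ and $\R e_3$. The region $|x_1|\asymp r$ is described by the intermediate lines, which are not invariant under dilations.
\end{example}

\begin{example}[\emph{Failure of regular variation}]\label{ex:plateau}
On $(\R/2\pi\Z)^3$ consider the fields
\[
\partial_1,\qquad\partial_2,\qquad(\sin x_1)^2\partial_3,\qquad\phi(x_2)\partial_3,
\]
where $\phi\ge0$ is smooth, and take $s=3$. Since $|\phi'|\le C\sqrt\phi$, we have $\Lambda\asymp r^3(\sin^2x_1+\phi(x_2)+r^2)$. So \eqref{eq:FP} and \eqref{eq:NSW} below give
\[
N(\lambda)\asymp\lambda^{3/2}\int\bigl(\phi(x_2)+\lambda^{-1}\bigr)^{-1/2}dx_2 .
\]
Let $l_j=2^{-j^2}$ and $\alpha_j=\exp(-1/l_{j+1})$. Choose $\phi$ vanishing only at $0$, nondecreasing in $|x_2|$ on $[-\pi,\pi]$, and equal to $\alpha_j$ when $2l_{j+1}\le|x_2|\le l_j$. Fix $t>0$ and let $\lambda=t/\alpha_j$. For large $j$ the integral is comparable to the contribution of the $j$-th plateau. Hence
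\[
\frac{N(t/\alpha_j)}{N(1/\alpha_j)}\asymp\frac{t^2}{(1+t)^{1/2}}\qquad\text{for }j\ge j(t),
\]
with constants independent of $t$. The right hand side is not comparable to a power of $t$, so $N$ is not regularly varying.
\end{example}

\subsection{Volume and heat kernel bounds}\label{sec:heat}

From \eqref{eq:Lambda} we get $\Lambda(x,r)\le\Lambda(x,tr)\le t^Q\Lambda(x,r)$ for $t\ge1$, and $cr^Q\le\Lambda(x,r)\le Cr^n$ for $r\le1$. For $x\in M$ and $r>0$ we define
\[
E=E_{x,r}:\fg\to M,\qquad E(v)=\exp(\beta^rv)(x),
\]
where $\exp$ is the flow at time $1$. By \cite{NSW}, for $0<r\le1$,
\begin{equation}\label{eq:NSW}
\mu(B(x,r))\asymp\Lambda(x,r),\qquad E_{x,r}(U_1)\subset B(x,Cr).
\end{equation}
Since $E_{x,r}(U_T)=E_{x,Tr}(U_1)$, comparing the balls about $x$ and about $y$ gives
\begin{equation}\label{eq:move}
\Lambda(x,r)\le CT^Q\Lambda(y,r)\qquad\text{if }y\in E_{x,r}(U_T)\text{ and }1\le T\le1/r .
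\end{equation}

Let $K_t(x,y)$ be the kernel of $e^{-t\Delta}$. The estimates of Jerison and S\'anchez-Calle \cite{JS} imply
\[
\|K_t(x,\cdot)\|_\infty+\sqrt t\,\|X_iK_t(x,\cdot)\|_\infty\le\frac C{\mu(B(x,\sqrt t))},\qquad0<t\le1 .
\]
For $t\ge1$ both sup norms are bounded. Thus, for all $t>0$ and $0<r\le1$,
\begin{equation}\label{eq:JS}
\|K_{tr^2}(x,\cdot)\|_\infty+r\|X_iK_{tr^2}(x,\cdot)\|_\infty\le C\,\frac{1+t^{-a/2}}{\Lambda(x,r)} .
\end{equation}

Given $x$ and $r$, we put $A=r\sqrt\Delta$. We identify functions on $M$ with distributions by means of $\mu$, and we use the rescaled norms
\[
\|u\|_{(j)}=\Lambda(x,r)^{1/2}\,\|(1+A^2)^ju\|_{L^2(\mu)},\qquad j\in\Z .
\]
We also introduce the rescaled spectral measure
\[
\sigma_{x,r}=\Lambda(x,r)\sum_k\varphi_k(x)^2\,\delta_{r\sqrt{\lambda_k}} .
\]

\begin{lemma}\label{lem:dirac}
Let $0<r\le1$, $1\le T\le1/r$ and $0<\zeta\le1$. Then
\begin{align}
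\|\delta_y\|_{(-a)}&\le CT^{Q/2}&&\text{for }y\in E(U_T),\label{eq:d1}\\
\|\delta_y-\delta_x\|_{(-a)}&\le C\zeta^{1/2}&&\text{for }y\in E(U_\zeta).\label{eq:d2}
\end{align}
Moreover $\sigma_{x,r}$ satisfies \eqref{eq:temp}, and $\Lambda(x,r)|u(x)|\le C\|u\|_{(a)}$ for all $u\in C^\infty(M)$.
\end{lemma}

\begin{proof}
We have $(1+A^2)^{-2a}=\Gamma(2a)^{-1}\int_0^\infty t^{2a-1}e^{-t}e^{-tr^2\Delta}\,dt$. By \eqref{eq:JS}, the kernel $F$ of this operator satisfies
\[
F(y,y)\le\frac C{\Lambda(y,r)},\qquad|F(y,y)-F(y,z)|\le\frac{C\,d(y,z)}{r\,\Lambda(y,r)} .
\]
The squares of the norms in \eqref{eq:d1} and \eqref{eq:d2} are $\Lambda(x,r)F(y,y)$ and $\Lambda(x,r)\bigl(F(x,x)+F(y,y)-2F(x,y)\bigr)$. So both bounds follow from \eqref{eq:NSW} and \eqref{eq:move}. Next, $\int(1+\tau^2)^{-2a}d\sigma_{x,r}=\|\delta_x\|_{(-a)}^2\le C$. Finally, $\Lambda(x,r)|u(x)|\le\|u\|_{(a)}\|\delta_x\|_{(-a)}$.
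\end{proof}

\subsection{Nilpotent approximation at a given scale}\label{sec:approx}

The map $\beta^r$ is almost a homomorphism. More precisely, for $v,w\in\fg$ and $y\in M$,
\begin{equation}\label{eq:bracket}
[\beta^rv,\beta^rw](y)=\beta^r_y\bigl([v,w]+R^r_y(v,w)\bigr),
\end{equation}
where $R^r_y:\fg\times\fg\to\fg$ is bilinear and $\|R^r\|_{C^j(M)}\le C_jr$ for $r\le1$. To see this, let $v\in V_i$ and $w\in V_j$. If $i+j\le s$ we take $R^r_y(v,w)=0$. Otherwise $[v,w]=0$, and we take
\[
R^r_y(v,w)=r^{i+j}D_{1/r}\,\iota_y\bigl([\beta v,\beta w](y)\bigr),
\]
where $\iota_y$ is a right inverse of $\beta^1_y$ depending smoothly on $y$.

\begin{proposition}\label{prop:near}
There is $\theta=\theta(m,s)\in(0,1]$ such that
\[
\dist(\fk(x,r),\fh(x,r))\le Cr^\theta\qquad\text{for all }x\in M\text{ and }0<r\le1 .
\]
\end{proposition}

\begin{proof}
If two vector fields vanish at $x$, so does their bracket. By \eqref{eq:bracket}, $[v,w]+R^r_x(v,w)\in\fk(x,r)$ for all $v,w\in\fk(x,r)$. On orthogonal projections $\pi$ of corank $n$ consider the polynomial
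\[
\Theta(\pi)=\sum_{i,j}\bigl|(1-\pi)[\pi e_i,\pi e_j]\bigr|^2 .
\]
Its zero set is $\cS$, and its value at $\fk(x,r)$ is at most $Cr^2$. The \L ojasiewicz inequality \cite[Corollary~2.6.7]{BCR} gives $\dist(\pi,\cS)^L\le C\,\Theta(\pi)$. Only finitely many $n$ are possible for given $m$ and $s$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:lift}
There is $\eps_0=\eps_0(m,s)>0$ such that the following hold for $x\in M$, $r\le r_0$ and $1\le T\le r^{-\eps_0}$.
\begin{itemize}
\item[(i)] A point $v\in U_{3T}$ satisfies $E(v)=x$ if and only if $v\in\fk(x,r)$.
\item[(ii)] On $U_{3T}$ we have $dE_v=\beta^r_{E(v)}\circ B(v)$, where $B(v)\in GL(\fg)$ and
\[
\|B-B_0\|_{C^j(U_{3T})}+\|B^{-1}-B_0^{-1}\|_{C^j(U_{3T})}\le C_j\,rT^{L_j}\qquad\text{for all }j .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $v\in U_{3T}$ and $V=\beta^rv$. Let $\Phi_t$ be the flow of $V$, and let $y(t)=\Phi_t(x)$. We have $|D_rv|\le CrT^s$, which is as small as we wish if $\eps_0$ and $r_0$ are small.

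(i) If $V(x)=0$, then $E(v)=x$. Suppose $V(x)\ne0$. For $t\in[0,1]$ the curve $y(t)$ stays in a convex chart of a fixed finite atlas, where $V$ has Lipschitz constant at most $1/4$. Therefore $\sup_t|y(t)-x|\le\frac43|V(x)|$, and
\[
|y(1)-x-V(x)|\le\tfrac14\sup_t|y(t)-x|\le\tfrac13|V(x)| .
\]
Hence $y(1)\ne x$.

(ii) For $w\in\fg$, the variation of constants formula reads
\[
dE_v(w)=d\Phi_1\int_0^1(\Phi_t^*\beta^rw)(x)\,dt .
\]
Put $S(t,v)=R^r_{y(t)}(v,\cdot)$, and let $b(t)\in\fg$ solve
\[
b'+[v,b]+S(t,v)b=w,\qquad b(0)=0 .
\]
By \eqref{eq:bracket},
\[
\frac d{dt}\bigl(\Phi_t^*\beta^rb(t)\bigr)(x)=\Phi_t^*\bigl([V,\beta^rb]+\beta^rb'\bigr)(x)=(\Phi_t^*\beta^rw)(x).
\]
So $dE_v(w)=\beta^r_{E(v)}b(1)$, and we define $B(v)w=b(1)$.

The point $y(t)=\exp(t\beta D_rv)(x)$ is a fixed smooth function of $(t,D_rv,x)$, and these variables range in a compact set. Hence $|\partial_v^\alpha S|\le C_\alpha rT^s$ for every multi-index $\alpha$. We write the equation for $b$ as
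\begin{equation}\label{eq:volterra}
b(t)=\int_0^te^{-(t-t')\ad v}w\,dt'-\int_0^te^{-(t-t')\ad v}S(t',v)b(t')\,dt' .
\end{equation}
The exponential is polynomial in $v$. So the last integral defines an operator on $C([0,1],\fg)$ of norm at most $CrT^L$, which is at most $1/2$ for small $\eps_0$ and $r_0$. Differentiating \eqref{eq:volterra} in $v$ and arguing by induction on $|\alpha|$, we get $|\partial_v^\alpha b|\le C_\alpha T^{L_\alpha}|w|$. At $t=1$ the first integral in \eqref{eq:volterra} equals $B_0(v)w$, and every $v$-derivative of the second carries a factor $r$. This proves the bound for $B-B_0$. Since $B_0^{-1}$ is polynomial, we may decrease $\eps_0$ and $r_0$ so that $|B_0^{-1}(B-B_0)|\le1/2$. Then $B$ is invertible, and the bound for $B^{-1}-B_0^{-1}$ follows.
\end{proof}

\subsection{Push-forward of functions}\label{sec:push}

Let $x,r,T$ be as in Lemma~\ref{lem:lift}, and let $u$ be a smooth function on $\G$ supported in $U_{2T}$. We define
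\[
q(u)=\int_\G u(v)\,\delta_{E(v)}\,dv .
\]
By Lemma~\ref{lem:lift}(ii), $E$ is a submersion on $U_{3T}$. So $q(u)$ is a smooth function on $M$.

\begin{proposition}\label{prop:q}
If $\eps_0(m,s)$ and $r_0$ are small enough, then
\begin{gather}
A^2q(u)=q(\cL u)+r\,q(Pu),\label{eq:q1}\\
\|q(u)\|_{(-a)}\le CT^L\|u\|_{C^0},\qquad\|q(u)\|_{(3a)}\le CT^L\|u\|_{C^{8a}},\label{eq:q2}\\
\Bigl|\Lambda(x,r)\,q(u)(x)-\int_{\fh(x,r)}u\Bigr|\le Cr^\theta T^L\|u\|_{C^1}.\label{eq:q3}
\end{gather}
Here $P$ is a differential operator of order at most two, whose coefficients have $C^j(U_{3T})$ norms at most $C_jT^{L_j}$.
\end{proposition}

\begin{proof}
The fields $\widetilde Y_i=B^{-1}e_i$ satisfy $dE(\widetilde Y_i)=rX_i$. Thus, for $\varphi\in C^\infty(M)$,
\[
(A^2\varphi)\circ E=\widetilde\cL(\varphi\circ E),\qquad
\widetilde\cL=-\sum_{i=1}^m\bigl(\widetilde Y_i^2+r\,((\dv X_i)\circ E)\,\widetilde Y_i\bigr).
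\]
The operator $\cL$ is symmetric. By Lemma~\ref{lem:lift}(ii), the transpose of $\widetilde\cL$ is therefore $\cL+rP$, with $P$ as stated. Integration by parts gives \eqref{eq:q1}.

The first bound in \eqref{eq:q2} follows from \eqref{eq:d1} and Minkowski's inequality. The second follows from the first, because
$(1+A^2)^{4a}q(u)=q\bigl((1+\cL+rP)^{4a}u\bigr)$.

To prove \eqref{eq:q3}, write $\fk=\fk(x,r)$ and $\fh=\fh(x,r)$. For a subspace $\mathfrak l$ and an endomorphism $Z$ of $\fg$, let $J(\mathfrak l,Z)$ be the absolute value of the determinant of the compression of $Z$ to $\mathfrak l^\perp$. By Lemma~\ref{lem:lift}(i), the fibre of $E$ over $x$ coincides with $\fk$ in $U_{3T}$. Along it, the normal Jacobian of $E$ is $\Lambda(x,r)J(\fk,B(v))$. The coarea formula gives
\[
\Lambda(x,r)\,q(u)(x)=\int_\fk\frac{u(v)}{J(\fk,B(v))}\,dv .
\]
If $v\in\fh$, then $\ad v$ is nilpotent and preserves $\fh$. So $B_0(v)$ induces a unipotent map of $\fg/\fh$, and $J(\fh,B_0(v))=1$. By Proposition~\ref{prop:near} there is an orthogonal map $O$ with $O\fh=\fk$ and $|O-1|\le Cr^\theta$. For $v\in\fh$ with $Ov\in U_{2T}$, Lemma~\ref{lem:lift}(ii) then yields
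\[
|J(\fk,B(Ov))-1|\le Cr^\theta T^L\le\tfrac12 ,
\]
provided $\eps_0$ and $r_0$ are small. Also $|u(Ov)-u(v)|\le Cr^\theta T^s\|u\|_{C^1}$, and both functions vanish for $|v|\ge CT^s$. The change of variables $v\mapsto Ov$ now gives \eqref{eq:q3}.
\end{proof}

\section{The Weyl law}\label{sec:weyl}

The standing assumptions of this section are:
\begin{itemize}
\item[(A1)] $M$ is a closed connected smooth manifold with a smooth positive density $\mu$;
\item[(A2)] $X_1,\dots,X_m$ are smooth vector fields whose brackets of length at most $s$ span $TM$.
\end{itemize}
The functions $w$ and $W$ are those of Definition~\ref{def:W}. By Lemma~\ref{lem:model} and the bounds on $\Lambda$,
\begin{equation}\label{eq:Wsize}
c\lambda^{n/2}\le W(\lambda)\le C\lambda^{Q/2}.
\end{equation}

\begin{theorem}\label{thm:main}
There is $\gamma=\gamma(m,s)\in(0,1)$ such that, under (A1) and (A2), the following statements hold.
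\begin{itemize}
\item[$(a)$] There is $\lambda_*$ such that, for all $\lambda\ge\lambda_*$ and all $x\in M$,
\[
e(x,\lambda-\lambda^{1-\gamma})<w(x,\lambda)<e(x,\lambda+\lambda^{1-\gamma}).
\]
\item[$(b)$] If $\nu_k=\inf\{\lambda\ge1\mid W(\lambda)\ge k\}$, then $\lambda_k=\nu_k\bigl(1+O(\nu_k^{-\gamma})\bigr)$ as $k\to\infty$.
\item[$(c)$] There is a set $\mathcal E\subset[1,\infty)$ with $\int_{\mathcal E}d\lambda/\lambda<\infty$ such that, for $\lambda\in[1,\infty)\setminus\mathcal E$,
\[
|N(\lambda)-W(\lambda)|\le\int_M|e(x,\lambda)-w(x,\lambda)|\,d\mu(x)\le C\lambda^{-\gamma/2}W(\lambda).
\]
\end{itemize}
If in addition $s\le2$, then $e(x,\lambda)/w(x,\lambda)\to1$ uniformly on $M$ as $\lambda\to\infty$. In particular $N(\lambda)\sim W(\lambda)$, with no exceptional set.
\end{theorem}

\begin{remark}
Statement $(a)$ implies $W(\lambda-2\lambda^{1-\gamma})\le N(\lambda)\le W(\lambda+2\lambda^{1-\gamma})$ for large $\lambda$. So, in any step, $N\sim W$ without exceptions as soon as $W(\lambda')/W(\lambda)\to1$ whenever $\lambda\to\infty$ and $\lambda'/\lambda\to1$. This is the case if $W$ is regularly varying. Statement $(a)$ also gives $\lambda_{k+1}-\lambda_k=O(\lambda_k^{1-\gamma})$ for every sub-Laplacian.
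\end{remark}

The main estimate is proved in Section~\ref{sec:comp}. Statements $(a)$, $(b)$ and $(c)$ are deduced from it in Section~\ref{sec:sharp}, and the last assertion in Section~\ref{sec:two}.

\subsection{Comparison of spectral measures}\label{sec:comp}

\begin{theorem}[Comparison]\label{thm:comp}
There is $\eps=\eps(m,s)\in(0,\theta]$ such that, for all $x\in M$, all $r\le r_0$ and all $f$ of type $T$ with $1\le T\le r^{-\eps}$,
\[
\Bigl|\int f\,d\sigma_{x,r}-\int f\,d\sigma_{\fh(x,r)}\Bigr|\le Cr^\eps[f].
\]
\end{theorem}

\begin{proof}
We may assume that $[f]=1$ and $T\le r^{-\eps_0}$. Consider the smooth function
\[
g=f(A)\delta_x-q(k_f).
\]
We show that $g$ is small in a weak norm and controlled in a strong one.

Fix a smooth $\chi\ge0$ supported in $U_1$, with integral $1$. For $0<\zeta\le1$ put $\chi_\zeta=\zeta^{-Q}\chi\circ D_{1/\zeta}$ and $u_t=\cos(t\sqrt\cL)\chi_\zeta$. For $|t|\le T$ the function $u_t$ is smooth and supported in $U_{2T}$. By \eqref{eq:sob}, $\|u_t\|_{C^2}\le C(T/\zeta)^L$. From \eqref{eq:q1} we get
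\[
(\partial_t^2+A^2)\,q(u_t)=r\,q(Pu_t),
\]
with initial data $q(\chi_\zeta)$ and $0$. Duhamel's formula gives
\[
q(u_t)-\cos(tA)\,q(\chi_\zeta)=r\int_0^t\frac{\sin((t-t')A)}{A}\,q(Pu_{t'})\,dt' .
\]
The operator under the integral has norm at most $T$ with respect to $\|\cdot\|_{(-a)}$. We estimate $q(Pu_{t'})$ by \eqref{eq:q2} and integrate against $\hat f(t)/2\pi$. Since $\|\hat f\|_{L^1}\le CT$, formula \eqref{eq:cos} yields
\begin{equation}\label{eq:c1}
\|q(\chi_\zeta*k_f)-f(A)q(\chi_\zeta)\|_{(-a)}\le Cr(T/\zeta)^L .
\end{equation}

Next we remove the mollifier. Since $|f|\le1$, \eqref{eq:d2} gives
\begin{equation}\label{eq:c2}
\|f(A)q(\chi_\zeta)-f(A)\delta_x\|_{(-a)}\le C\zeta^{1/2}.
\end{equation}
The group law is polynomial, so $|z^{-1}v-v|\le C\zeta T^L$ for $z\in U_\zeta$ and $v\in U_{2T}$. By \eqref{eq:kf}, $\|\chi_\zeta*k_f-k_f\|_{C^0}\le C\zeta T^L$. Hence, by \eqref{eq:q2},
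\begin{equation}\label{eq:c3}
\|q(\chi_\zeta*k_f)-q(k_f)\|_{(-a)}\le C\zeta T^L .
\end{equation}
We add \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3}, and we choose $\zeta=r^{1/(L+1)}$, with $L$ as in \eqref{eq:c1}. This gives $\theta'=\theta'(m,s)>0$ such that
\[
\|g\|_{(-a)}\le Cr^{2\theta'}T^L .
\]

For the strong norm, $p\ge4a$ implies $\|f(A)\delta_x\|_{(3a)}\le\|\delta_x\|_{(-a)}\le C$. Also $\|q(k_f)\|_{(3a)}\le CT^L$, by \eqref{eq:kf} and \eqref{eq:q2}. Lemma~\ref{lem:dirac} and the Cauchy--Schwarz inequality now give
\[
\Lambda(x,r)|g(x)|\le C\|g\|_{(a)}\le C\|g\|_{(-a)}^{1/2}\|g\|_{(3a)}^{1/2}\le Cr^{\theta'}T^L .
\]
By definition, $\Lambda(x,r)\,(f(A)\delta_x)(x)=\int f\,d\sigma_{x,r}$. By \eqref{eq:q3}, \eqref{eq:kf} and \eqref{eq:period}, the number $\Lambda(x,r)\,q(k_f)(x)$ differs from $\int f\,d\sigma_{\fh(x,r)}$ by at most $Cr^\theta T^L$. The total error is at most $C(r^\theta+r^{\theta'})T^L$. It suffices to choose $\eps\le\eps_0$ with $(L+1)\eps\le\min(\theta,\theta')$.
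\end{proof}

For the heat kernel the choice of $\fh(x,r)$ can be eliminated, and we obtain a formula in phase space. Let $h=e^{-\cL}\delta_0$. This is a Schwartz function on $\fg$ \cite{FS}. Let $\hat h$ be its Euclidean Fourier transform.

\begin{corollary}
As $r\to0$, uniformly in $x\in M$,
\[
K_{r^2}(x,x)=\frac{1+O(r^\eps)}{(2\pi)^n}\int_{T_x^*M}\hat h(\xi\circ\beta^r_x)\,d\xi ,
\]
where $d\xi$ is the measure dual to $\mu_x$.
\end{corollary}

\begin{proof}
Let $f(\tau)=e^{-\tau^2}$ and $T=r^{-\eps}$. Cutting off $\hat f$ smoothly, we get $f_T$ of type $T$ with $[f-f_T]\le C/T$. Both spectral measures satisfy \eqref{eq:temp}, so Theorem~\ref{thm:comp} gives
\[
\Lambda(x,r)K_{r^2}(x,x)=\int f\,d\sigma_{\fh(x,r)}+O(r^\eps).
\]
The last integral is at least $c$, by Lemma~\ref{lem:model}. It equals $\int_{\fh(x,r)}h$, since the heat kernel of $H\backslash\G$ based at $o$ is $\Pi h$. By Proposition~\ref{prop:near} we may replace $\fh(x,r)$ by $\fk(x,r)$, with error $O(r^\theta)$. By Fourier inversion, $\int_{\fk(x,r)}h$ is $(2\pi)^{-n}$ times the integral of $\hat h$ over the annihilator of $\fk(x,r)$. The map $\xi\mapsto\xi\circ\beta^r_x$ parametrizes this annihilator, with Jacobian $\Lambda(x,r)$.
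\end{proof}

\subsection{Spectral function and eigenvalues}\label{sec:sharp}

Let $0<\eta\le\min(\eta_0,1/20)$ and $T=\eta^{-2}$. For $\kappa\in[1/2,2]$ let $f_\kappa$ be the convolution of ${\bf 1}_{[-\kappa,\kappa]}$ with $T\psi(T\,\cdot)$. It is of type $T$, and it satisfies $0\le f_\kappa\le1$ and $[f_\kappa]\le C$. By \eqref{eq:far},
\[
|f_\kappa(\tau)-{\bf 1}_{[0,\kappa]}(\tau)|\le C\eta^{4a}(1+\tau^2)^{-2a}\qquad\text{if }\tau\ge0\text{ and }|\tau-\kappa|\ge\eta .
\]
Thus, if $\sigma$ is any of the measures $\sigma_{x,r}$ or $\sigma_\fh$, the bound \eqref{eq:temp} gives
\begin{equation}\label{eq:sandwich}
\sigma([0,\kappa-\eta])-C\eta^{4a}\le\int f_\kappa\,d\sigma\le\sigma([0,\kappa+\eta])+C\eta^{4a}.
\end{equation}

\begin{proof}[Proof of $(a)$]
Let $r=\lambda^{-1/2}$, $\fh=\fh(x,r)$ and $\eta=r^{\eps/(2Q+1)}$. Then $T=\eta^{-2}\le r^{-\eps}$, and both $r^\eps$ and $\eta^{4a}$ are at most $\eta^{2Q+1}$. We apply Theorem~\ref{thm:comp} to $f_{1+5\eta}$ and $f_{1-5\eta}$, and we use \eqref{eq:sandwich} for both measures. This gives
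\begin{align*}
\sigma_{x,r}([0,1+6\eta])&\ge\sigma_\fh([0,1+4\eta])-C\eta^{2Q+1},\\
\sigma_{x,r}([0,1-6\eta])&\le\sigma_\fh([0,1-4\eta])+C\eta^{2Q+1}.
\end{align*}
On the other hand, \eqref{eq:nogap} with $\kappa=1\pm2\eta$ gives
\[
\sigma_\fh([0,1+4\eta])\ge\rho(\fh)+c\eta^{2Q},\qquad\sigma_\fh([0,1-4\eta])\le\rho(\fh)-c\eta^{2Q}.
\]
So, for $r$ below a threshold independent of $x$,
\[
\sigma_{x,r}([0,1-6\eta])<\rho(\fh)<\sigma_{x,r}([0,1+6\eta]).
\]
Since $\sigma_{x,r}([0,\kappa])=\Lambda(x,r)\,e(x,\kappa^2\lambda)$, statement $(a)$ holds for any positive $\gamma<\eps/(4Q+2)$.
\end{proof}

Put $\lambda^\pm=\lambda\pm\lambda^{1-\gamma}$. Integrating $(a)$ we obtain \eqref{eq:intro}, that is,
\begin{equation}\label{eq:int}
N(\lambda^-)<W(\lambda)<N(\lambda^+),\qquad\lambda\ge\lambda_* .
\end{equation}

\begin{proof}[Proof of $(b)$]
By \eqref{eq:Wsize}, for large $k$ we have $W<k$ on $[1,\lambda_*]$. Let $\lambda\ge\lambda_*$. By \eqref{eq:int}, $W(\lambda)<k$ if $\lambda^+<\lambda_k$, and $W(\lambda)>k$ if $\lambda^-\ge\lambda_k$. Hence $|\nu_k-\lambda_k|\le2\lambda_k^{1-\gamma}$ for large $k$, which proves $(b)$.
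\end{proof}

\begin{proof}[Proof of $(c)$]
The function $G(t)=\log N(e^t)$ is nonnegative and nondecreasing. By \eqref{eq:Wsize} and \eqref{eq:int}, $G(t)\le Ct$ for large $t$. Let $j$ be a large integer and $h_j=2e^{-\gamma j}$. If $\lambda=e^t$ with $t\in[j,j+1]$, then
\[
\log\frac{N(\lambda^+)}{N(\lambda^-)}\le G(t+h_j)-G(t-h_j).
\]
The integral of the right hand side over $[j,j+1]$ is at most $2h_jG(j+2)\le Cje^{-\gamma j}$. So the set of $t\in[j,j+1]$ for which the left hand side exceeds $\lambda^{-\gamma/2}$ has measure at most $Cje^{-\gamma j/2}$. These bounds are summable. Let $\mathcal E$ consist of the corresponding values of $\lambda$, together with a bounded initial interval.

Both $e(x,\lambda)$ and $w(x,\lambda)$ lie between $e(x,\lambda^-)$ and $e(x,\lambda^+)$. Therefore, for $\lambda\notin\mathcal E$,
\[
\int_M|e(x,\lambda)-w(x,\lambda)|\,d\mu\le N(\lambda^+)-N(\lambda^-)\le C\lambda^{-\gamma/2}N(\lambda^-)\le C\lambda^{-\gamma/2}W(\lambda).\qedhere
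\]
\end{proof}

\subsection{Removal of the exceptional set in step two}\label{sec:two}

We first give a criterion which is valid in any step.

\begin{proposition}\label{prop:noatom}
Suppose that $\sigma_\fh(\{1\})=0$ for every $\fh\in\cS$ which is a limit of subspaces $\fk(x_j,r_j)$ with $r_j\to0$. Then $e(x,\lambda)/w(x,\lambda)\to1$ uniformly on $M$.
\end{proposition}

\begin{proof}
Let $x_j\in M$ and $r_j\to0$, and put $\fh_j=\fh(x_j,r_j)$. Passing to a subsequence, we may assume that $\fh_j\to\fh\in\cS$. By Proposition~\ref{prop:near}, $\fk(x_j,r_j)\to\fh$ as well. Since $\rho\asymp1$, it is enough to show that $\sigma_j([0,1])\to\rho(\fh)$, both for $\sigma_j=\sigma_{\fh_j}$ and for $\sigma_j=\sigma_{x_j,r_j}$.

For a fixed $f$ of type $T$ we have $\int f\,d\sigma_j\to\int f\,d\sigma_\fh$. In the first case this follows from \eqref{eq:period}, because $k_f$ is continuous with compact support. The second case then follows from Theorem~\ref{thm:comp}. Taking $f=f_{1\pm\eta}$ with $\eta$ fixed, we deduce from \eqref{eq:sandwich} that every limit point of $\sigma_j([0,1])$ lies between
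\[
\sigma_\fh([0,1-2\eta])-C\eta^{4a}\qquad\text{and}\qquad\sigma_\fh([0,1+2\eta])+C\eta^{4a}.
\]
Since $\sigma_\fh(\{1\})=0$, both bounds tend to $\rho(\fh)$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:main}]
Let $s\le2$ and $\fh\in\cS$. By Proposition~\ref{prop:noatom} it suffices to prove that $1$ is not an eigenvalue of $\cL_\fh$ in $L^2(H\backslash\G)$.

For $\ell\in\fg^*$ let $\pi_\ell$ be the irreducible representation given by the orbit method, and let $\fh^0\subset\fg^*$ be the annihilator of $\fh$. By \cite{CGG}, the representation of $\G$ on $L^2(H\backslash\G)$ is a direct integral of multiples of irreducible representations, and its measure class is the image of the Lebesgue class of $\fh^0$ under $\ell\mapsto\pi_\ell$. So we must show that
\[
Z=\{\ell\in\fh^0\mid1\text{ is an eigenvalue of }\pi_\ell(\cL)\}
\]
has Lebesgue measure zero in $\fh^0$.

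Let $\pm i\omega_1,\dots,\pm i\omega_d$, with $\omega_j>0$, be the nonzero eigenvalues of the skew matrix $(\ell([e_i,e_j]))_{i,j\le m}$. Let $\ell_0$ be the restriction of $\ell$ to the kernel of this matrix in $V_1$. Since $s\le2$, the operator $\pi_\ell(\cL)$ is the sum of the constant $|\ell_0|^2$ and of $d$ independent harmonic oscillators with frequencies $\omega_j$. For $t>0$ the eigenvalues of $\pi_{t\ell}(\cL)$ are therefore
\[
t^2|\ell_0|^2+t\sum_{j=1}^d(2k_j+1)\omega_j,\qquad k_1,\dots,k_d\in\{0,1,2,\dots\}.
\]
If $\ell\ne0$, each of these is strictly increasing in $t$. Hence $Z$ meets every ray from the origin in an at most countable set. Integration in polar coordinates shows that $Z$ has measure zero.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ABB} A.~Agrachev, D.~Barilari and U.~Boscain. \emph{A Comprehensive Introduction to Sub-Riemannian Geometry}. Cambridge University Press, 2020.

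\bibitem{AMY} I.~Androulidakis, O.~Mohsen and R.~Yuncken. A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture. arXiv:2201.12060.

\bibitem{Bel} A.~Bella\"{\i}che. The tangent space in sub-Riemannian geometry. In \emph{Sub-Riemannian Geometry}, Progr. Math. 144, pages 1--78. Birkh\"auser, 1996.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.}, 17:15--53, 1982.

\bibitem{CC} H.~Chen and H.-G.~Chen. Estimates of eigenvalues for subelliptic operators on compact manifold. \emph{J. Math. Pures Appl.}, 131:64--87, 2019.

\bibitem{CHT1} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat. Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results. arXiv:2004.06461.

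\bibitem{CHT2} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat. Spectral asymptotics for sub-Riemannian Laplacians. arXiv:2212.02920.

\bibitem{CGG} L.~Corwin, F.~P.~Greenleaf and G.~Gr\'elaud. Direct integral decompositions and multiplicities for induced representations of nilpotent Lie groups. \emph{Trans. Amer. Math. Soc.}, 304:549--583, 1987.

\bibitem{FP} C.~Fefferman and D.~H.~Phong. Subelliptic eigenvalue problems. In \emph{Conference on Harmonic Analysis in Honor of Antoni Zygmund}, pages 590--606. Wadsworth, 1983.

\bibitem{FS} G.~B.~Folland and E.~M.~Stein. \emph{Hardy Spaces on Homogeneous Groups}. Princeton University Press, 1982.

\bibitem{Goo} R.~Goodman. Lifting vector fields to nilpotent Lie groups. \emph{J. Math. Pures Appl.}, 57:77--85, 1978.

\bibitem{HN} B.~Helffer and J.~Nourrigat. \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}. Progr. Math. 58. Birkh\"auser, 1985.

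\bibitem{Hor67} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119:147--171, 1967.

\bibitem{Hor68} L.~H\"ormander. The spectral function of an elliptic operator. \emph{Acta Math.}, 121:193--218, 1968.

\bibitem{JS} D.~Jerison and A.~S\'anchez-Calle. Estimates for the heat kernel for a sum of squares of vector fields. \emph{Indiana Univ. Math. J.}, 35:835--854, 1986.

\bibitem{Mel} R.~Melrose. Propagation for the wave group of a positive subelliptic second-order differential operator. In \emph{Hyperbolic Equations and Related Topics}, pages 181--192. Academic Press, 1986.

\bibitem{MS} A.~Menikoff and J.~Sj\"ostrand. On the eigenvalues of a class of hypoelliptic operators. \emph{Math. Ann.}, 235:55--85, 1978.

\bibitem{Met} G.~M\'etivier. Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques. \emph{Comm. Partial Differential Equations}, 1:467--519, 1976.

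\bibitem{Moh} O.~Mohsen. Tangent groupoid and tangent cones in sub-Riemannian geometry. arXiv preprint, 2022.

\bibitem{NSW} A.~Nagel, E.~M.~Stein and S.~Wainger. Balls and metrics defined by vector fields I: basic properties. \emph{Acta Math.}, 155:103--147, 1985.

\bibitem{RS} L.~P.~Rothschild and E.~M.~Stein. Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.}, 137:247--320, 1976.

\bibitem{Sik} A.~Sikora. Riesz transform, Gaussian bounds and the method of wave equation. \emph{Math. Z.}, 247:643--662, 2004.

\bibitem{Urs} A.~L.~Ursitti. Spectral asymptotics for operators of H\"ormander type. arXiv:1310.8649.

\end{thebibliography}}

\end{document}
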